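\documentclass[11pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Int}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Virtual embeddings in codimension three]{Virtual Embeddings of Aspherical Manifolds in Codimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed aspherical $n$-manifold whose fundamental group is virtually compact special. We prove that if $M$ is PL, then some finite cover of $M$ has a locally flat embedding in $\R^{n+3}$, and that in general this codimension cannot be lowered. If $M$ is smooth and its rational Pontryagin classes vanish, then a finite cover embeds smoothly in $\R^{n+3}$, and embeds in $\R^{n+2}$ once a point is removed. This applies to every closed hyperbolic manifold with cubulated fundamental group, for which the theorem of Deligne and Sullivan provides only an immersion. For arbitrary smooth $M$ in this class, the rational normal Pontryagin classes are the only obstruction to embedding an orientable finite cover in a given even codimension $k\ge 4$. The proof uses a tower of covers whose monodromies lift to braid groups. Its transfer maps exist after two suspensions, and in the limit they make the fundamental class spherical.
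\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected manifold of dimension $n\ge 3$. We say that $M$ {\em virtually embeds in codimension $k$} if some finite cover of $M$ embeds in $\R^{n+k}$. This paper asks how small $k$ can be when $M$ is hyperbolic or, more generally, aspherical.

For immersions the question has a classical answer. Using his work with Deligne on flat bundles~\cite{DS}, Sullivan showed that every closed hyperbolic manifold has a stably parallelizable finite cover~\cite[p.~553]{Sullivan} (see also~\cite{Okun}). By Smale--Hirsch theory, such a cover immerses in $\R^{n+1}$. This does not settle the question for embeddings, because for every $k$ there are closed parallelizable manifolds that do not embed in codimension $k$~\cite{HS}. In low dimensions there is no difficulty: closed $3$-manifolds embed in $\R^5$~\cite{Wall3}, and closed spin $4$-manifolds of signature zero embed in $\R^6$~\cite{CS, Ruberman}. In high dimensions the general theorem for orientable manifolds gives codimension $n-1$~\cite{HH}. For the class of manifolds considered here, we know of no earlier bound on the codimension that is independent of $n$. We will show that three extra dimensions are enough, apart from the obstruction that Pontryagin classes impose in the smooth category.

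The statement needs one definition. A group is {\em virtually compact special} if it has a subgroup of finite index that is the fundamental group of a compact special cube complex, in the sense of Haglund and Wise~\cite{HW}. We call a manifold {\em admissible} if it is closed, connected and aspherical, and its fundamental group is virtually compact special. A finite cover of an admissible manifold is admissible, and so is a product of admissible manifolds.

\begin{example}\label{Ex: Admissible}
By Agol's theorem~\cite{Agol}, a word-hyperbolic group is virtually compact special as soon as it is {\em cubulated}, that is, acts properly and cocompactly on a CAT(0) cube complex. Admissible manifolds include the closed hyperbolic $3$-manifolds~\cite{Agol}, the closed arithmetic real hyperbolic manifolds of every dimension other than seven~\cite{BHW, BW, Agol}, and the non-arithmetic hybrids of Gromov and Piatetski-Shapiro~\cite{BHW, Wise}. They also include the Gromov--Thurston manifolds~\cite{Giralt} and the manifolds produced by the strict hyperbolization of Charney and Davis~\cite{CD, LR}.
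\end{example}

If $M$ is smooth, let $\bar p_j(M)\in H^{4j}(M;\Q)$ be the $j$-th rational Pontryagin class of its stable normal bundle. Here is our main result.

\begin{theorem}\label{T: Main}
Let $M$ be an admissible manifold of dimension $n\ge 3$.
\begin{enumerate}
\item If $M$ is PL, then some finite cover of $M$ has a locally flat PL embedding in $\R^{n+3}$.
\item If $M$ is smooth and its rational Pontryagin classes vanish, then there is a finite cover $M'$ that embeds smoothly in $\R^{n+3}$, and such that the complement of a point in $M'$ embeds smoothly in $\R^{n+2}$. Both embeddings have trivial normal bundle.
\item Suppose that $M$ is smooth and $k\ge 4$ is even. Then some orientable finite cover of $M$ embeds smoothly in $\R^{n+k}$ if and only if $\bar p_j(M)=0$ for all $j\ge k/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $M$ is smooth and orientable, and that $\bar p_r(M)$, with $r\ge 1$, is the highest nonzero normal Pontryagin class. By part (3), the least codimension in which $M$ virtually embeds smoothly is $2r+1$ or $2r+2$. (For $r=1$, the lower bound holds because an orientable submanifold of codimension at most two in a Euclidean space has trivial normal bundle.)
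\end{remark}

The first part of the theorem is optimal in the following sense.

\begin{proposition}\label{P: Sharp}
For every $n\ge 4$ there is an admissible PL $n$-manifold none of whose finite covers has a locally flat PL embedding in $\R^{n+2}$.
\end{proposition}

The rational Pontryagin classes of a hyperbolic manifold vanish, for instance by Sullivan's theorem. So part (2) has the following special case.

\begin{corollary}\label{C: Hyperbolic}
Every closed hyperbolic $n$-manifold with cubulated fundamental group has a finite cover that embeds smoothly in $\R^{n+3}$ with trivial normal bundle. In particular, closed hyperbolic submanifolds of $\R^{n+3}$ of dimension $n$ exist for every $n\ge 3$.
\end{corollary}

Here ``hyperbolic submanifold'' refers to the diffeomorphism type; the embeddings are not claimed to be isometric. In the presence of a reflection, the puncture in part (2) can be avoided.

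\begin{corollary}\label{C: Reflection}
Let $M$ be as in Theorem~\ref{T: Main}(2). Suppose that some finite cover of $M$ has a smooth involution whose fixed set has a component of codimension one. Then $M$ virtually embeds smoothly in codimension two.
\end{corollary}

\begin{remark}
We do not know whether the involution is needed. Nor do we know whether Corollary~\ref{C: Hyperbolic} holds for all closed hyperbolic manifolds, since our proof uses the cubulation in an essential way. The proof gives no bound on the degree of the cover.
\end{remark}

We now describe the proof. Suppose for simplicity that $M$ is framed, so that it has a fundamental class in stable homotopy. Browder~\cite{BrowderICM} showed, for simply connected $M$, that a desuspension of this class to a map $S^{n+2}\to \Sigma^2M_+$ yields an embedding of $M$ in $S^{n+3}$. His argument works for any fundamental group, because the surgery takes place in the complement of $M$. The difficulty is to desuspend. As in the work of Deligne and Sullivan, the obstructions are torsion, and one hopes to kill them in a finite cover $M'$. But the map that relates the fundamental classes of $M$ and $M'$ is the transfer. In general it exists only stably, so it carries no information about desuspensions.

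There is one situation in which the transfer exists after two suspensions. Call a cover $M'\to M$ {\em braided} if it lifts to an embedding of $M'$ in $M\times\C$. Such covers were studied by Hansen~\cite{Hansen}, and nested families of them are the standard way to embed solenoids in codimension two~\cite{CF}. Collapsing the complement of a neighborhood of $M'$ gives a map $\Sigma^2M_+\to\Sigma^2M'_+$. We show that admissible manifolds have enough braided covers.

\begin{proposition}\label{P: Tower}
An admissible manifold $M$ has a tower of finite covers
$$M\longleftarrow M_1\longleftarrow M_2\longleftarrow\cdots$$
such that $M_1$ is orientable, each cover $M_{i+1}\to M_i$ is braided, and
$$\colim_i H^j(M_i;Q)=0$$
for every $j\ge 1$ and every torsion abelian group $Q$.
\end{proposition}

By Poincar\'e duality, the telescope of the resulting maps $\Sigma^2M_{i+}\to \Sigma^2M_{i+1,+}$ has the mod $p$ homology of $S^{n+2}$ for every prime $p$. There is then no room for a torsion obstruction, and the fundamental class desuspends in the telescope. By compactness it desuspends at a finite stage. To save one more dimension for the punctured manifold, we run the same argument on the complements of the nested manifolds $M_i\times D^2$.

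{\bf Outline of the sections.} Section~\ref{S: Preliminaries} fixes conventions and states the results that we quote about special groups and surgery. Section~\ref{S: Braided} proves Proposition~\ref{P: Tower} and draws some consequences for homology and for vector bundles. Section~\ref{S: Caps} gives a homotopy-theoretic criterion for embedding in codimension zero. Section~\ref{S: Desuspension} contains the desuspension argument. In Section~\ref{S: Proof} we prove Theorem~\ref{T: Main}, Proposition~\ref{P: Sharp} and Corollary~\ref{C: Reflection}.

\section{Preliminaries}\label{S: Preliminaries}

\subsection{Conventions}
Covers are finite and connected, except when they arise as pullbacks. Homology has integer coefficients unless others are shown. For a space $X$ we use the identifications
$$\Sigma^jX_+=(X\times S^j)/(X\times *)=(X\times D^j)/(X\times S^{j-1}).$$
We write $\pi^s_*$ for reduced stable homotopy. A {\em framing} of a smooth manifold is a stable trivialization of its tangent bundle. The framed bordism group of a pointed space $X$ in degree $m$ is $\pi^s_m(X_+)=\pi^s_m(S^0)\oplus\pi_m^s(X)$. An element of $\pi_m^s(X)$ {\em desuspends} if it lies in the image of $\pi_m(X)$. The rationalization of a simply connected space $E$ is denoted $E_\Q$. Corners are rounded without comment.

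\subsection{Right-angled Artin groups}\label{S: RAAG}
The right-angled Artin group of a finite graph has a generator for each vertex, and a relation for each edge saying that its two ends commute. It is the fundamental group of a finite complex. Any set of vertices generates a right-angled Artin subgroup, and this subgroup is a retract: send the other generators to $1$.

Let $A$ be such a group and let $v$ be a vertex. Let $B$ be the subgroup generated by all other vertices, and $C\le B$ the subgroup generated by the neighbors of $v$. Then $A$ is the HNN extension
$$A=\langle B, v\mid vcv^{-1}=c \text{ for } c\in C\rangle.$$
Hence $A$ acts without inversions on a tree with vertex set $A/B$ and edge set $A/C$~\cite{Serre}. We call it the {\em Bass--Serre tree} of $A$.

The only property of special groups that we use is the following.

\begin{theorem}[Haglund--Wise~\cite{HW}]\label{T: HW}
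A virtually compact special group has a subgroup $\Gamma$ of finite index for which there are a right-angled Artin group $A$, a subgroup $A_1\le A$ of finite index containing $\Gamma$, and a retraction $A_1\to\Gamma$.
\end{theorem}

\subsection{Surgery}
In the next two statements, duality for a Poincar\'e pair is meant with integer coefficients. The first space of the pair is simply connected, so there are no other coefficients to consider.

\begin{theorem}[{\cite[Chapter II, \S1]{BrowderBook}}]\label{T: Surgery}
Let $(C,\partial C)$ be a Poincar\'e pair of dimension $m\ge 5$ with $C$ simply connected. Let $g\colon (W,\partial W)\to (C,\partial C)$ be a normal map of degree one from a compact smooth manifold, which is a homotopy equivalence on the boundary. Then $g$ is normally bordant, relative to the boundary, to a homotopy equivalence $W'\to C$ if and only if its surgery obstruction in $L_m(\Z)$ vanishes. The obstruction is an invariant of normal bordism, and it is additive when normal maps are glued along their boundaries.
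\end{theorem}

\begin{theorem}[Browder--Casson--Sullivan--Wall; {\cite[Corollary 11.3.1]{WallBook}}]\label{T: BCSW}
Let $M$ be a closed PL manifold of dimension $n\ge 2$. Suppose that $(C, M\times S^2)$ is a finite Poincar\'e pair of dimension $n+3$, that $C$ is simply connected, and that $(M\times D^3)\cup C\simeq S^{n+3}$. Then $M$ has a locally flat PL embedding in $S^{n+3}$.
\end{theorem}

This is a special case of the theorem that Poincar\'e embeddings of codimension at least three are realized by PL embeddings. The conditions on Whitehead torsion in the general theorem are vacuous here, since $C$ and $S^{n+3}$ are simply connected.

\section{Braided covers}\label{S: Braided}

\subsection{Braided subgroups}
\begin{definition}
A cover $p\colon X'\to X$ is {\em braided} if there is a continuous function $h\colon X'\to\C$ that is injective on every fiber of $p$. A subgroup $H\le G$ of finite index $d$ is {\em braided in $G$} if the action of $G$ on $G/H$ lifts to a homomorphism from $G$ to the braid group on $d$ strands.
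\end{definition}

Let $X$ be a connected CW complex. Then a cover of $X$ is braided exactly when the corresponding subgroup of $\pi_1X$ is braided. Indeed, a function $h$ amounts to a map from $X$ to the space of $d$-element subsets of $\C$ that pulls the tautological cover back to $p$, and this space is a classifying space for the braid group. This criterion is due to Hansen~\cite{Hansen}; see also~\cite{Kolay}.

\begin{lemma}\label{L: Closure}
\begin{enumerate}
\item If $H$ is braided in $G$ and $\phi\colon G'\to G$ is a homomorphism, then $\phi^{-1}(H)$ is braided in $G'$.
\item Every subgroup of finite index in a free group is braided.
\item Let $G$ be the fundamental group of a finite complex. If $H$ is braided in $G$ and $K$ is braided in $H$, then $K$ is braided in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The cover that corresponds to $\phi^{-1}(H)$ is a component of a pullback of a braided cover.

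(2) The braid group surjects onto the symmetric group, so a homomorphism from a free group lifts.

(3) Let $X''\xrightarrow{p'}X'\xrightarrow{p}X$ be the corresponding covers of a finite complex, braided by functions $h'$ and $h$. By compactness, $h'$ is bounded and the distance between two values of $h$ on the same fiber is bounded below. So $hp'+\epsilon h'$ is injective on the fibers of $pp'$ for small $\epsilon>0$.
\end{proof}

\begin{proposition}\label{P: Cofinal}
Every subgroup $K$ of finite index in a right-angled Artin group $A$ contains a subgroup that is braided in $A$.
\end{proposition}
\begin{proof}
We use induction on the number of generators, starting with the trivial group. We may assume that $K$ is normal. Let $B$ be as in Section~\ref{S: RAAG}, with retraction $\rho\colon A\to B$. By induction, $B\cap K$ contains a subgroup $B'$ that is braided in $B$. By Lemma~\ref{L: Closure}(1), the subgroup $A'=\rho^{-1}(B')$ is braided in $A$.

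We have $A'\cap B=B'$. We also have $A'B=A$, because $A'$ contains the kernel of $\rho$. So $A'$ acts transitively on the vertices of the Bass--Serre tree, and its vertex stabilizers are conjugates of $B'$. Let $N\le A'$ be the normal subgroup that they generate. Then $A'/N$ is the fundamental group of the quotient graph~\cite{Serre}, so it is free. Since $K$ is normal and contains $B'$, it contains $N$. Therefore $A'\cap K$ is the preimage of a subgroup of finite index in $A'/N$. It is braided in $A'$ by parts (1) and (2) of Lemma~\ref{L: Closure}, and hence braided in $A$ by part (3).
\end{proof}

\subsection{The tower}
The next lemma says that right-angled Artin groups are good in the sense of Serre. This is known~\cite{Lorensen}; we include the short proof of the form that we need.

\begin{lemma}\label{L: Good}
Let $H$ be a subgroup of finite index in a right-angled Artin group $A$, and let $Q$ be a finite abelian group with trivial action. Every class $x\in H^j(H;Q)$ with $j\ge 1$ restricts to zero on some subgroup of finite index.
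\end{lemma}
\begin{proof}
For $j=1$, take the kernel of $x$. For $j\ge 2$ we use induction on the number of generators of $A$. The action of $H$ on the Bass--Serre tree gives an exact sequence
$$\prod_e H^{j-1}(H_e;Q)\stackrel{\delta}{\longrightarrow} H^j(H;Q)\longrightarrow\prod_w H^j(H_w;Q).$$
Here $e$ and $w$ run over representatives of the finitely many orbits of edges and vertices. The sequence is natural under restriction to subgroups.

Each stabilizer has finite index in a conjugate $D$ of $B$ or $C$, so the induction hypothesis applies to it. Moreover, $D$ is a retract of $A$. Thus every subgroup of finite index in $D$ is the intersection of $D$ with a subgroup of finite index in $A$. We can therefore find a normal subgroup $H'\le H$ of finite index such that $x$ vanishes on $H'_w$ for each representative $w$. By normality, $x$ vanishes on all vertex stabilizers of $H'$. Hence $x|_{H'}=\delta y$ for some $y$.

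The finitely many components of $y$ have degree $j-1\ge 1$. The same argument, applied to the edges, gives a normal subgroup $H''\le H'$ of finite index on which $y$ restricts to zero. Then $x|_{H''}=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P: Tower}]
Choose $\Gamma\le\pi_1M$ and a retraction $r\colon A_1\to\Gamma$, with $A_1\le A$, as in Theorem~\ref{T: HW}. The group $A$ has countably many subgroups of finite index. By Proposition~\ref{P: Cofinal}, there is a sequence $H_1\ge H_2\ge\cdots$ of braided subgroups of $A$ such that every subgroup of finite index contains some $H_i$. Put $\Gamma_i=\Gamma\cap H_i$, and let $M_i$ be the corresponding cover of $M$. Since $\Gamma_{i+1}=\Gamma_i\cap H_{i+1}$, Lemma~\ref{L: Closure}(1) shows that $M_{i+1}\to M_i$ is braided.

Let $Q$ be finite and $j\ge 1$, and take $x\in H^j(M_i;Q)=H^j(\Gamma_i;Q)$. By Lemma~\ref{L: Good}, the class $r^*x\in H^j(r^{-1}(\Gamma_i);Q)$ vanishes on some $H_l\le r^{-1}(\Gamma_i)$ with $l\ge i$. Since $r$ is the identity on $\Gamma_l\le H_l$, the class $x$ vanishes on $\Gamma_l$. The same conclusion follows for torsion groups $Q$, because the cohomology of a closed manifold commutes with filtered colimits of coefficients. In particular $w_1$ vanishes on some $M_i$, and we discard the earlier terms.
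\end{proof}

From now on we fix such a tower, with an orientation of $M_1$ pulled back to all the $M_i$. We are free to discard finitely many terms.

\begin{lemma}\label{L: Rational}
\begin{enumerate}
\item The colimit of the groups $H_j(M_i)$ along the transfer maps is a rational vector space for $j<n$. For $j=n$, the transfers are isomorphisms of infinite cyclic groups.
\item If $E$ is simply connected, then $\colim_i[M_i,E]\to\colim_i[M_i,E_\Q]$ is a bijection.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Poincar\'e duality identifies the transfer on $H_j$ with the pullback on $H^{n-j}$. This gives the claim for $j=n$. For $d\ge 1$ and $l\ge 2$, consider the colimit of the Bockstein sequences
$$H^{d-1}(M_i;\Z/l)\longrightarrow H^d(M_i)\stackrel{l}{\longrightarrow}H^d(M_i)\longrightarrow H^d(M_i;\Z/l).$$
The last term is zero in the colimit. So is the first term if $d\ge 2$, and the first map is zero if $d=1$. Thus multiplication by $l$ is bijective on $\colim_i H^d(M_i)$.

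(2) The homotopy fiber $F$ of $E\to E_\Q$ is connected, and its homotopy groups are torsion abelian groups. The obstructions to lifting a map from $M_i$ lie in the groups $H^{j+1}(M_i;\pi_jF)$ with $j\ge 1$. The obstructions to lifting a homotopy relative to its ends lie in the groups $H^j(M_i;\pi_jF)$ with $j\ge 1$. The coefficients are untwisted. Each obstruction vanishes after $i$ is increased, and there are at most $n$ of them to kill in turn.
\end{proof}

\begin{lemma}\label{L: Bundle}
Let $M$ be smooth.
\begin{enumerate}
\item If the rational Pontryagin classes of $M$ vanish, then some $M_i$ has a framing.
\item Let $k\ge 4$ be even, and suppose that $\bar p_j(M)=0$ for $j\ge k/2$. Then over some $M_i$ there is a vector bundle $\xi$ of rank $k$ such that $TM_i\oplus\xi$ is stably trivial and the sphere bundle $S(\xi)$ is fiber homotopy trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
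The Pontryagin classes identify $BSO_\Q$ with $\prod_{j\ge 1}K(\Q,4j)$. So (1) follows from Lemma~\ref{L: Rational}(2).

For (2), note that $BSO(k-1)_\Q\to BSO_\Q$ is the inclusion of the factors with $j<k/2$. Hence the stable normal bundle lifts rationally to $BSO(k-1)$. Apply the surjectivity in Lemma~\ref{L: Rational}(2) to $BSO(k-1)$, and the injectivity to $BSO$. We find that the stable normal bundle of some $M_i$ is represented by an oriented bundle $\xi_0$ of rank $k-1$. The bundle $\xi=\xi_0\oplus\R$ has zero Euler class. Since $k-1$ is odd, the classifying space for oriented fibrations with fiber $S^{k-1}$ is rationally $K(\Q,k)$, by means of the Euler class. It is also simply connected. So $S(\xi)$ becomes fiber homotopy trivial after $i$ is increased again.
\end{proof}

\section{Caps and embeddings}\label{S: Caps}
This section adapts Browder's embedding theorem~\cite{BrowderICM}. We need a version in codimension zero, with no assumption on the fundamental group.

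\begin{definition}
Let $N$ be a compact connected oriented $m$-manifold with nonempty boundary. A {\em cap} for $N$ is a map $f\colon\partial N\to Z$, where $Z$ is simply connected and has the homotopy type of a finite complex, such that the homotopy pushout $N\cup_fZ$ is contractible. If $N$ is smooth and framed, the {\em class} of the cap is the component in $\pi^s_{m-1}(Z)$ of the framed bordism class of $(\partial N,f)$.
\end{definition}

\begin{example}\label{Ex: Cap}
Let $P$ be a closed connected oriented manifold, and let $q\colon P\times S^{k-1}\to\Sigma^{k-1}P_+$ be the quotient map. The pushout $(P\times D^k)\cup_q\Sigma^{k-1}P_+$ is the quotient of $P\times D^k$ by its deformation retract $P\times *$, so it is contractible. Therefore $q$ is a cap for $P\times D^k$ when $k\ge 3$. More generally, let $\xi$ be an oriented vector bundle of rank $k\ge 3$ over $P$, and let $\phi\colon S(\xi)\to P\times S^{k-1}$ be a fiber homotopy equivalence. Then $q\phi$ is a cap for the disk bundle $D(\xi)$.
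\end{example}

For any cap, contractibility and excision give $\tilde H_j(Z)\cong H_{j+1}(N,\partial N)$. Thus $H_{m-1}(Z)$ is infinite cyclic, generated by $f_*[\partial N]$, and the higher homology of $Z$ is zero. We will regard $f$ as an inclusion by passing to its mapping cylinder.

\begin{lemma}\label{L: Poincare}
Let $f\colon \partial N\to Z$ be a cap, and suppose that $\sigma\colon S^{m-1}\to Z$ represents a generator of $H_{m-1}(Z)$. Put $C=Z\cup_\sigma e^m$. Then $H_m(C)=0$, the union $N\cup C$ is homotopy equivalent to $S^m$, and $(C,\partial N)$ is a Poincar\'e pair of dimension $m$.
\end{lemma}
\begin{proof}
The choice of $\sigma$ gives $H_m(C)=H_{m-1}(C)=0$. The space $S=N\cup C$ is a contractible space with an $m$-cell attached, so $S\simeq S^m$. The map $H_m(S)\to H_m(S,C)=H_m(N,\partial N)$ is an isomorphism, and we orient $S$ compatibly with $N$. Cap product with $[S]$ maps the cohomology sequence of $(S,C)$ to the homology sequence of $(S,N)$. The maps $H^j(S,C)\to H_{m-j}(N)$ and $H^j(S)\to H_{m-j}(S)$ are isomorphisms, by duality for $N$ and for $S$. By the five lemma, so is $H^j(C)\to H_{m-j}(S,N)=H_{m-j}(C,\partial N)$.
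\end{proof}

\begin{proposition}\label{P: Criterion}
Let $N$ be a compact connected framed smooth manifold of dimension $m\ge 5$. If $N$ has a cap whose class desuspends, then $N$ embeds smoothly in $\R^m$.
\end{proposition}
\begin{proof}
Let $\sigma\colon S^{m-1}\to Z$ be a desuspension of the class of the cap $f$. Its Hurewicz image is $f_*[\partial N]$, so Lemma~\ref{L: Poincare} applies. Let $C$ be the resulting space.

The framed bordism class of $\partial N\to C$ is zero. Its component in $\pi^s_{m-1}(S^0)$ vanishes because $\partial N$ bounds $N$. Its component in $\pi^s_{m-1}(C)$ vanishes because $\sigma$ is null-homotopic in $C$. So there are a compact framed manifold $W$ with $\partial W=\partial N$ and a map $g\colon W\to C$ extending $f$. Since $H_m(C)=0$, the boundary map $H_m(C,\partial N)\to H_{m-1}(\partial N)$ is injective. Hence $g$ has degree one. The framing makes $g$ a normal map, with the trivial bundle over $C$.

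Consider the closed framed manifold $P=N\cup W$. We may add to $W$ a disjoint copy of $-P$, mapped to a point. After doing so, we may assume that $P$ is framed null-bordant. The degree one normal map
$$\mathrm{id}\cup g\colon P\longrightarrow N\cup C\simeq S^m$$
is then normally bordant to a homotopy equivalence. The reason is that a class in $\pi_m^s(S^m_+)=\pi_m^s(S^0)\oplus\Z$ is determined by its underlying framed manifold and its degree. By additivity, the surgery obstruction of $g$ is zero.

Theorem~\ref{T: Surgery} now provides a smooth manifold $W'$ with $\partial W'=\partial N$, and a homotopy equivalence $W'\to C$ extending $f$. Thus $N\cup W'$ is a smooth homotopy sphere. Remove a point from the interior of $W'$. Since $m\ge 5$, what remains is diffeomorphic to $\R^m$~\cite{Stallings}, and it contains $N$.
\end{proof}

\section{Desuspension in the tower}\label{S: Desuspension}

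\subsection{A lemma on telescopes}
\begin{lemma}\label{L: Telescope}
Let $Z_1\to Z_2\to\cdots$ be a sequence of simply connected spaces of the homotopy type of CW complexes, and let $r\ge 3$. Assume that
\begin{enumerate}
\item[(a)] $\colim_i\tilde H_j(Z_i)$ is a rational vector space for each $j<r$;
\item[(b)] the maps $H_r(Z_i)\to H_r(Z_{i+1})$ are isomorphisms of infinite cyclic groups;
\item[(c)] $Z_1$ is homotopy equivalent to a suspension.
\end{enumerate}
Then the Hurewicz map $\pi_r(Z_i)\to H_r(Z_i)$ is onto for all large $i$. Moreover, for every $\alpha\in\pi_r^s(Z_1)$, the image of $\alpha$ in $\pi^s_r(Z_i)$ desuspends for all large $i$.
\end{lemma}
\begin{proof}
Let $T$ be the mapping telescope. Homology, homotopy and stable homotopy all take the telescope to the colimit. So it is enough to show that the map $\pi_r^s(T)\to H_r(T)$ is an isomorphism and that the map $\pi_r(T)\to H_r(T)$ is onto.

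By (a), $\tilde H_j(T;Q)=0$ for $j<r$ and every finite abelian group $Q$. The stable stems in positive degrees are finite. The first claim therefore follows from the Atiyah--Hirzebruch spectral sequence.

For the second claim, choose a map $T\to K(\Z,r)$ that is an isomorphism on $H_r$, and let $F$ be its homotopy fiber. Then $F$ is simply connected. Consider the Serre spectral sequence of the fibration
$$K(\Z,r-1)\longrightarrow F\longrightarrow T.$$
The transgression $H_r(T)\to H_{r-1}(K(\Z,r-1))$ is an isomorphism. We also have $H_1(T)=0$ and $H_r(K(\Z,r-1))=0$. It follows that $H_j(F)\cong H_j(T)$ for $j<r$, and that $H_r(F)=0$. Thus $F\to F_\Q$ is an isomorphism on homology in degrees at most $r$. By Whitehead's theorem, $\pi_{r-1}(F)$ is a rational vector space.

The Hurewicz map of $T$ is the first map in the exact sequence
$$\pi_r(T)\longrightarrow\Z\longrightarrow\pi_{r-1}(F).$$
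So its cokernel is torsion-free. On the other hand, a simply connected suspension is rationally a wedge of spheres. By (c), some nonzero multiple of the generator of $H_r(Z_1)$ is spherical. By (b), the cokernel is finite. Hence it is zero.
\end{proof}

\subsection{The transfer after two suspensions}\label{S: Transfer}
Put $N_i=M_i\times D^2$. Let $p\colon M_{i+1}\to M_i$ be the covering map, braided by a function $h$. After rescaling, we may assume that $|h|<1$. If $M$ is smooth we may take $h$ to be smooth, since injectivity on fibers is an open condition. For small $\epsilon>0$, the formula
$$(x,z)\longmapsto (p(x),\,h(x)+\epsilon z)$$
embeds $N_{i+1}$ in the interior of $N_i$. We regard these embeddings as inclusions $N_1\supset N_2\supset\cdots$. Collapsing the complement of the interior of $N_{i+1}$ gives a map
$$t_i\colon\Sigma^2M_{i+}=N_i/\partial N_i\longrightarrow N_{i+1}/\partial N_{i+1}=\Sigma^2M_{i+1,+}.$$
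This is the usual Pontryagin--Thom construction of the transfer (compare~\cite{KP}). In homology it induces the transfer of $p$. In framed bordism, it sends a framed manifold $L\to M_i$ to the pullback $L\times_{M_i}M_{i+1}\to M_{i+1}$, with the pulled back framing.

\begin{proposition}\label{P: TwoSuspensions}
For all large $i$, the generator of $H_{n+2}(\Sigma^2M_{i+})$ is spherical. Given $\alpha\in\pi^s_{n+2}(\Sigma^2M_{1+})$, the image of $\alpha$ in $\pi^s_{n+2}(\Sigma^2M_{i+})$ desuspends for all large $i$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{L: Telescope} to the maps $t_i$, with $r=n+2$. Conditions (a) and (b) hold by Lemma~\ref{L: Rational}(1), and (c) is clear.
\end{proof}

\subsection{The complements}
Let $M$ be smooth. Choose a closed $n$-disk $D_i\subset M_i$, and put $M_i^\circ=M_i\setminus\Int D_i$. A framing of $M_1$ gives a framing of $N_1$, which restricts to a framing of $M_i^\circ\times D^2\subset N_i\subset N_1$.

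\begin{proposition}\label{P: Punctured}
Suppose that $M_1$ is framed. For all large $i$, the manifold $M_i^\circ\times D^2$ has a cap whose class desuspends.
\end{proposition}
\begin{proof}
Let $Y_1$ be the mapping cylinder of the quotient map $\partial N_1=M_1\times S^1\to\Sigma M_{1+}$, and let $X=N_1\cup_{\partial N_1}Y_1$. As in Example~\ref{Ex: Cap}, the space $X$ is contractible. Define subspaces of $X$ by
$$Y_i=Y_1\cup(N_1\setminus\Int N_i),\qquad Z_i=Y_i\cup(D_i\times D^2).$$
Then $Y_1\subset Y_2\subset\cdots$, and $X/Y_i=N_i/\partial N_i$. So there are isomorphisms
$$\tilde H_j(Y_i)\cong H_{j+1}(N_i,\partial N_i)\cong H_{j-1}(M_i),$$
under which the inclusions $Y_i\subset Y_{i+1}$ induce the transfers.

The space $X$ is the union of $M_i^\circ\times D^2$ and $Z_i$ along $\partial(M_i^\circ\times D^2)$. Up to homotopy, $M_i$ is obtained from $D_i$ by attaching cells of positive dimension. Hence $X$ is obtained from $Z_i$ by attaching cells of dimension at least three. It follows that $Z_i$ is simply connected, and so the inclusion $\partial(M_i^\circ\times D^2)\to Z_i$ is a cap.

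Relative to $Y_i$, the space $Z_i$ deformation retracts to $Y_i$ with a $2$-cell attached along the meridian $*\times S^1\subset \partial N_i$. This meridian generates $H_1(Y_i)\cong\Z$. Therefore $H_j(Y_i)\to H_j(Z_i)$ is an isomorphism for $j\ge 2$. Since $Z_{i+1}$ is simply connected, the inclusion $Y_i\to Z_{i+1}$ extends to a map $Z_i\to Z_{i+1}$. Choose such an extension for every $i$. For $j\ge 2$, these maps induce the transfers on $H_j(Z_i)\cong H_{j-1}(M_i)$. By Lemma~\ref{L: Rational}(1), they satisfy conditions (a) and (b) of Lemma~\ref{L: Telescope} with $r=n+1$. Condition (c) holds because $Z_1$ is equivalent to $\Sigma M_{1+}$ with the meridian collapsed, which is $\Sigma M_1$.

Let $\alpha\in\pi^s_{n+1}(Z_1)$ be the class of the framed manifold $\partial N_1\subset Y_1\subset Z_1$. The composite $Z_1\to Z_i$ restricts to the inclusion on $Y_1$. For $i\ge 2$, the manifold $N_1\setminus\Int(M_i^\circ\times D^2)$ lies in $Z_i$, and it is a framed bordism between $\partial N_1$ and $\partial(M_i^\circ\times D^2)$. So the image of $\alpha$ in $\pi^s_{n+1}(Z_i)$ is the class of our cap. By Lemma~\ref{L: Telescope}, it desuspends for all large $i$.
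\end{proof}

\section{Proof of the main theorem}\label{S: Proof}
One more statement is needed for the smooth case.

\begin{proposition}\label{P: Smooth}
Let $M$ be smooth, and let $\xi$ be a vector bundle of rank $k\ge 3$ over $M_1$. Suppose that $TM_1\oplus\xi$ is stably trivial and that $S(\xi)$ is fiber homotopy trivial. Let $\xi_i$ be the pullback of $\xi$ to $M_i$. Then for all large $i$, the manifold $M_i$ embeds smoothly in $\R^{n+k}$ with normal bundle $\xi_i$.
\end{proposition}
\begin{proof}
Choose a framing of $D(\xi)$ and a fiber homotopy equivalence $\phi\colon S(\xi)\to M_1\times S^{k-1}$. Pull both back to $M_i$. By Example~\ref{Ex: Cap}, we obtain a cap $S(\xi_i)\to\Sigma^{k-1}M_{i+}$ for $D(\xi_i)$. Let
$$\alpha_i\in\pi^s_{n+k-1}(\Sigma^{k-1}M_{i+})=\pi^s_n(M_{i+})=\pi^s_{n+2}(\Sigma^2M_{i+})$$
be its class.

We may assume that the component $S(\xi)\to S^{k-1}$ of $\phi$ is smooth. Let $L$ be the preimage of a regular value other than the base point. This is a closed framed $n$-manifold with a map to $M_1$. By the Pontryagin--Thom construction, $\alpha_i$ is represented, up to a fixed sign, by $L\times_{M_1}M_i\to M_i$. The description of $t_i$ in Section~\ref{S: Transfer} now shows that $t_{i*}\alpha_i=\alpha_{i+1}$.

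By Proposition~\ref{P: TwoSuspensions}, for all large $i$ the class $\alpha_i$ is represented by a map $S^{n+2}\to\Sigma^2M_{i+}$. Suspending this map $k-3$ times, we see that the class of the cap desuspends. By Proposition~\ref{P: Criterion}, $D(\xi_i)$ embeds in $\R^{n+k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: Main}]
(1) By Proposition~\ref{P: TwoSuspensions}, for large $i$ there is a map $S^{n+2}\to\Sigma^2M_{i+}$ that represents a generator of $H_{n+2}$. Apply Lemma~\ref{L: Poincare} to the cap $M_i\times S^2\to\Sigma^2M_{i+}$ for $M_i\times D^3$. The resulting pair $(C,M_i\times S^2)$ satisfies the hypotheses of Theorem~\ref{T: BCSW}. So $M_i$ has a locally flat PL embedding in $S^{n+3}$, and hence in $\R^{n+3}$.

(2) By Lemma~\ref{L: Bundle}(1), we may assume that $M_1$ is framed. Proposition~\ref{P: Smooth}, applied to the trivial bundle of rank three, embeds $M_i$ in $\R^{n+3}$ with trivial normal bundle for all large $i$. Since $n+2\ge 5$, Propositions~\ref{P: Punctured} and~\ref{P: Criterion} embed $M_i^\circ\times D^2$ in $\R^{n+2}$ for all large $i$. The interior of $M_i^\circ$ is diffeomorphic to the complement of a point in $M_i$. So we may take $M'=M_i$ for any sufficiently large $i$.

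(3) The condition is sufficient by Lemma~\ref{L: Bundle}(2) and Proposition~\ref{P: Smooth}. Conversely, suppose that an orientable finite cover $M'$ embeds in $\R^{n+k}$ with normal bundle $\nu$. Then $p_j(\nu)=0$ for $j>k/2$, because $\nu$ has rank $k$. The Euler class $e(\nu)$ is the restriction of a class on $\R^{n+k}$, so it is zero. Hence $p_{k/2}(\nu)=e(\nu)^2=0$. Finally, $H^*(M;\Q)\to H^*(M';\Q)$ is injective and takes $\bar p_j(M)$ to $p_j(\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P: Sharp}]
Let $P$ be the strict hyperbolization of a triangulation of $\C P^2$, performed as in~\cite{LR}. By~\cite{CD}, it is a closed orientable aspherical PL $4$-manifold, and there is a map $P\to\C P^2$ that is injective on rational cohomology and preserves rational Pontryagin classes. Thus $p_1(P)\ne 0$. By~\cite[Theorem 1.2]{LR}, the group $\pi_1P$ is virtually compact special. So $M=P\times T^{n-4}$ is admissible and orientable, and every finite cover $M'$ of $M$ has $p_1(M')\neq 0$ in rational cohomology.

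Suppose that $M'$ had a locally flat PL embedding in $\R^{n+2}$. Such an embedding has a normal $2$-disk bundle with orthogonal structure group~\cite{WallCodim2}. This bundle is orientable and has zero Euler class, so it is trivial. Then $M'\times\R^2$ is PL homeomorphic to an open subset of $\R^{n+2}$. This forces the rational Pontryagin classes of $M'$ to vanish, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C: Reflection}]
Replacing $M$ by a finite cover, we may assume that $M$ itself has an involution $\tau$ with a fixed component $F$ of codimension one. Choose a tubular neighborhood of $F$ on which $\tau$ acts by $-1$ in the fibers. Let $M'\to M$ be the cover given by Theorem~\ref{T: Main}(2), and let $F'$ be the preimage of $F$. Let $V$ be a component of the manifold obtained by cutting $M'$ along $F'$, and let $\iota\colon V\to M$ be the natural map. The boundary of $V$ is nonempty, so the double $DV$ is closed and connected.

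Define a map $DV\to M$ by $\iota$ on one copy of $V$ and by $\tau\iota$ on the other. The two formulas agree on $\partial V$, because $\tau$ fixes $F$. The map is a local diffeomorphism, because $\tau$ exchanges the two local sides of $F$. Hence $DV$ is a finite cover of $M$.

The manifold $V$ is diffeomorphic to a compact submanifold of $M'$ that misses $F'$. By Theorem~\ref{T: Main}(2), $V\times D^2$ embeds in $\R^{n+2}$. It contains $\partial(V\times[0,1])\cong DV$.
\end{proof}

\end{document}
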